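\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\tr}{tr}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\bigskip\noindent{\em Proof.}\ }

\title{ACM Subvarieties of Small Codimension\\ in Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
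We study nonsingular arithmetically Cohen--Macaulay subvarieties $Y$ of a
complex complete intersection $X$ that is nonsingular along $Y$. Our main result
is that if $Y$ has codimension $c$ in $X$ and dimension at least
$(c+1)^2(c^2-c+6)/3$, then $Y$ is cut out on $X$ by $c$ hypersurfaces. The bound
is independent of the degree of $Y$ and of the number and the degrees of the
equations of $X$, and $X$ need not be general. The principal step is to show that
the coordinate ring of $Y$ has finite projective dimension over that of $X$. We
do this by applying the Cayley--Hamilton theorem to Atiyah classes.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

By the theorem of Lefschetz and Grothendieck \cite{SGA2}, every effective divisor
on a nonsingular complete intersection of dimension at least three is cut out by
one hypersurface. In higher codimension one must restrict the singularities of
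the subvariety. For projective space, Hartshorne \cite{H} conjectured that a
nonsingular subvariety of codimension $c$ and dimension greater than $2c$ is a
complete intersection. This is known for varieties defined by quadrics \cite{IR},
and when the dimension is large compared with the degree \cite{H}, \cite{Ran},
\cite{BEL}, \cite{ESS}. For arithmetically Cohen--Macaulay (ACM) varieties of
codimension two or three one can use the structure theorems for finite free
resolutions \cite{PS}, \cite{BE}.

Less is known when the ambient variety $X$ is itself a complete intersection.
Griffiths and Harris \cite{GH} asked whether every curve on a general
hypersurface of large degree in $\PP^4$ is cut out by a surface. Voisin \cite{V}
showed that the answer is no. Mohan Kumar, Rao and Ravindra \cite{KRR2} then found,
on every nonsingular hypersurface of degree at least two and dimension at least
three, ACM subvarieties of codimension two, possibly singular, that do not extend
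to projective space. On the positive side there are splitting theorems for rank
two ACM bundles on hypersurfaces \cite{KRR1} and on general complete intersections
of high multidegree \cite{BR}, which apply to arithmetically Gorenstein
subvarieties of codimension two. Ravindra and Raychaudhury \cite{RR} extend a
class of codimension two ACM subvarieties of a general hypersurface, and Halic
\cite{Hal} gives criteria for subvarieties whose normal bundle is known to split.

This leaves the following question. Is a nonsingular ACM subvariety $Y$ of
codimension $c$ in a nonsingular complete intersection $X$ cut out by $c$
hypersurfaces, as soon as its dimension is large in terms of $c$ alone? If $X$ has
$e$ equations, then $Y$ has codimension $c+e$ in projective space. Since $e$ is
arbitrary, even the full conjecture of Hartshorne would not answer the question.
Nor do the structure theorems apply, because the free resolution of $Y$ over the
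coordinate ring of $X$ may be infinite, as it is for a line on a quadric surface.

Our main result $(5.3)$ answers the question affirmatively over $\C$, in every
codimension. It is enough that
\[
\dim Y \ \ge\ b(c) = \tfrac13 (c+1)^2(c^2-c+6),
\]
and $X$ need only be nonsingular along $Y$. We do not expect this bound to be
sharp, and we do not remove the ACM hypothesis. The step that deals with the
equations of $X$ holds more generally: the resolution of $Y$ over $X$ is finite
whenever the coordinate ring of $Y$ has depth greater than $b(c)$ $(4.4)$.

In \S1 we fix the notation and adapt Barth's theorem to show that the Chern
classes of the normal bundle are multiples of powers of the hyperplane class. \S2
reviews Atiyah classes. In \S3 we attach eigenvalues to the exterior powers of the
conormal bundle, and show that cohomology classes between sheaves with different
eigenvalues are killed by classes of bounded degree. \S4 proves the finiteness of
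the resolution. In \S5 we compare the eigenvalues with the degrees in this
resolution, to show that an equation of $Y$ of least degree is nonsingular along
$Y$. The main theorem follows by induction. \S6 has consequences and examples.

\section{Subvarieties of complete intersections}

We work over $\C$. Varieties are irreducible and reduced. Let
$S=\C[z_0,\dots,z_N]$. A {\em complete intersection} $X\subseteq\PP^N$ is the
scheme defined by a regular sequence $f_1,\dots,f_e$ of forms of positive degree,
where $e\ge0$. A subvariety of $\PP^N$ is {\em ACM} if its homogeneous coordinate
ring is Cohen--Macaulay.

\head{Hypotheses 1.1.} We let $X$ be a complete intersection of dimension $n$,
with coordinate ring $R=S/(f_1,\dots,f_e)$. We let $Y\subseteq X$ be a nonsingular
closed subvariety of dimension $m\ge1$ and codimension $c=n-m$, with coordinate
ring $A=R/I$. We assume that $X$ is nonsingular at every point of $Y$. We write
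$\cN$ for the normal bundle of $Y$ in $X$, and put
\[
\cE_q=\Lambda^q\cN^{\vee},\qquad 0\le q\le c .
\]
We say that $Y$ is a {\em complete intersection in} $X$ if $I$ is generated by $c$
forms.

\bigskip
The next result is a form of Barth's theorem \cite{Ba}. We follow Hartshorne's
proof \cite[\S2]{H}. Cohomology has complex coefficients, and $\eta$ denotes the
hyperplane class.

\head{Proposition 1.2.} {\em With the hypotheses $(1.1)$, assume $m\ge3c$. Then}
\begin{itemize}
\item[a)] {\em $R$ is a domain.}
\item[b)] {\em For $1\le k\le c$, the Chern class $c_k(\cN)\in H^{2k}(Y)$ is a
multiple of $\eta^k$. For $k=c$ it is a nonzero multiple.}
\end{itemize}

\pf The complement $\PP^N-X$ is a union of $e$ affine open sets, so its cohomology
vanishes in degrees $\ge N+e$. By Poincar\'e duality its cohomology with compact
supports vanishes in degrees $\le n$. Hence $H^j(\PP^N)\cong H^j(X)$ for $j<n$.

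Since $X$ is nonsingular along $Y$, the inclusion $i:Y\to X$ has a Gysin map
\[
i_*:H^j(Y)\cong H^{j+2c}(X,X-Y)\to H^{j+2c}(X),
\]
and $i^*i_*u=u\cdot c_c(\cN)$. We have $m>c$, so $2c<n$, and therefore
$i_*1=\delta\eta^c$ for some $\delta\in\C$. The class $\delta\eta^n=i_*(\eta^m)$
takes the value $\deg Y$ on the component of $X$ containing $Y$. Thus
$\delta\ne0$.

a) Any other irreducible component $Z$ of $X$ would be disjoint from $Y$, so $i_*1$
would restrict to zero on $Z$. This is impossible, since $\dim Z=n\ge c$ and $\eta$
is ample. So $X$ is irreducible. It is generically reduced and $R$ is
Cohen--Macaulay, hence $R$ is a domain.

b) We have $c_c(\cN)=i^*i_*1=\delta\eta^c$. Let $k<c$ and $u\in H^{2k}(Y)$. Since
$2k+2c<n$, we can write $i_*u=\beta\eta^{k+c}$ with $\beta\in\C$. Restricting to $Y$
gives $\eta^c(\delta u-\beta\eta^k)=0$. Since $2k+c\le m$, the hard Lefschetz
theorem on $Y$ gives $\delta u=\beta\eta^k$.

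\section{Atiyah classes}

In this section $Z$ is a nonsingular variety and $D^b(Z)$ is its bounded derived
category of coherent sheaves. We recall what we need about Atiyah classes from
\cite{At}, \cite{BF}, \cite{KM}. Their multiplicative structure was studied by
Kapranov \cite{K}. For a different use of them to detect complete intersections,
see Briggs and Iyengar \cite{BI}.

\head{Definition 2.1.} Let $\cW$ be a locally free sheaf on $Z$. For
$\cG,\cG'\in D^b(Z)$ and $k\ge0$ we put
\[
\Hom^k_{\cW}(\cG,\cG')=\Hom_{D^b(Z)}(\cG,\ \cG'\otimes\Lambda^k\cW[k]).
\]
Elements of these groups are composed using the exterior product, the degrees $k$
being added. When $\cW=\Omega_Z$ we omit it from the notation. A distinguished
triangle in either variable gives a long exact sequence for each $k$.

Note that $\Lambda^k\cW[k]$ is the $k$-th symmetric power of $\cW[1]$. So the
elements of $\Hom^k_{\cW}(\cO,\cO)$ act on every object, and they commute with all
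of the morphisms just defined.

\bigskip
Every $\cG\in D^b(Z)$ has an {\em Atiyah class}
$\alpha_{\cG}\in\Hom^1(\cG,\cG)$, defined by the sequence of first principal parts.
It has the following standard properties.

\head{Proposition 2.2.}
\begin{itemize}
\item[a)] {\em Atiyah classes are compatible with shifts and commute with the
morphisms of $D^b(Z)$.}
\item[b)] {\em If $g:Z'\to Z$ is a morphism of nonsingular varieties, then
$\alpha_{Lg^*\cG}$ is the image of $Lg^*\alpha_{\cG}$ under
$g^*\Omega_Z\to\Omega_{Z'}$.}
\item[c)] {\em If $\cG$ is represented by a bounded above complex of free
$\cO_Z$-modules of finite rank, then $\alpha_{\cG}$ is represented, up to sign, by
the exterior derivatives of the matrices of that complex.}
\item[d)] {\em If $Z$ is projective and $\cE,\cE'$ are locally free, then
$\Hom^k(\cE,\cE'[p])$ is the Dolbeault cohomology of
${\mathcal H}om(\cE,\cE')$-valued forms of type $(k,k+p)$, and composition is the
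product of forms. Up to a universal sign, $\alpha_{\cE}$ is the class of the
curvature of the Chern connection of any hermitian metric on $\cE$.}
\end{itemize}

\pf See \cite{BF} or \cite{KM} for a), b), c), and \cite{At}, \cite{K} for d). We
absorb the sign in d) into the definition of curvature.

\head{Corollary 2.3.} {\em In the situation of $(2.2d)$, we have
$\alpha_{\cE'}v=v\alpha_{\cE}$ for every $v\in\Hom^k(\cE,\cE'[p])$.}

\pf Represent $v$ by a $\bar\partial$-closed form. Let
$\nabla=\nabla^{1,0}+\bar\partial$ be the induced connection on
${\mathcal H}om(\cE,\cE')$, and let $\Theta,\Theta'$ be the two curvatures. Then
$\Theta'v-v\Theta=\pm\nabla^2v=\pm\bar\partial(\nabla^{1,0}v)$.

\head{Definition 2.4.} We say that $\cG$ is {\em built from} $\cG_1,\dots,\cG_s$ if
there are morphisms $0=\cG^{(0)}\to\cG^{(1)}\to\dots\to\cG^{(s)}=\cG$ whose cones
are shifts of $\cG_1,\dots,\cG_s$, in some order.

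\bigskip
A bounded complex is built from its terms, and also from its cohomology sheaves. If
two vertices of a distinguished triangle are built from two given lists, then the
third is built from the two lists together. The next statement is a version of the
``ghost lemma'', which goes back to Kelly \cite{Ke}.

\head{Lemma 2.5.} {\em Let $\cG$ be built from $\cG_1,\dots,\cG_s$, let
$\cT\in D^b(Z)$, and let $u\in\Hom^l(\cT,\cT)$.}
\begin{itemize}
\item[a)] {\em If $\alpha_{\cG_j}^{k_j}=0$ for each $j$, then
$\alpha_{\cG}^{k_1+\dots+k_s}=0$.}
\item[b)] {\em If $vu=0$ for all $v\in\Hom^k(\cT,\cG_j[p])$ and all $j,k,p$, then
$vu^s=0$ for all $v\in\Hom^k(\cT,\cG[p])$ and all $k,p$.}
\item[c)] {\em If $uv=0$ for all $v\in\Hom^k(\cG_j[p],\cT)$ and all $j,k,p$, then
$u^sv=0$ for all $v\in\Hom^k(\cG[p],\cT)$ and all $k,p$.}
\end{itemize}

\pf We use induction on $s$. After renumbering there is a triangle
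\[
\cG'\stackrel{\iota}{\longrightarrow}\cG\longrightarrow\cG''\longrightarrow\cG'[1],
\]
where $\cG'$ is built from $\cG_1,\dots,\cG_{s-1}$ and $\cG''$ is a shift of $\cG_s$.

a) By $(2.2a)$ the image of $\alpha_{\cG}^{k_s}$ in $\Hom^{k_s}(\cG,\cG'')$ is zero.
So $\alpha_{\cG}^{k_s}=\iota w$ for some $w$. With $k'=k_1+\dots+k_{s-1}$ we get
$\alpha_{\cG}^{k'}\iota w=\iota\alpha_{\cG'}^{k'}w=0$.

b) The image of $vu$ in $\Hom^{k+l}(\cT,\cG''[p])$ is zero. So $vu=\iota w$, and
$vu^s=\iota wu^{s-1}=0$.

c) This is dual to b).

\section{Eigenvalues of the conormal bundle}

Throughout this section we assume $(1.1)$, with $c\ge1$ and $m\ge3c$. We put
\[
D=\lfloor c^2/4\rfloor=\max_q\,q(c-q).
\]
Let $h\in H^1(Y,\Omega_Y)=\Hom^1(\cO_Y,\cO_Y)$ be the Atiyah class of $\cO_Y(-1)$.
It is a nonzero multiple of $\eta$, so $h^k\ne0$ for $k\le m$. The Atiyah class of
$\cO_Y(-d)$ is $d\cdot h$.

\head{Definition 3.1.} Let $\Theta$ be the curvature of a hermitian metric on
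$\cN^{\vee}$. Write $\sigma_k$ for the $k$-th elementary symmetric function, and
also for the corresponding invariant of a matrix. The class of $\sigma_k(\Theta)$
is a nonzero constant times $c_k(\cN)$. By $(1.2)$ and the Hodge decomposition,
there are complex numbers $\gamma_k$, with $\gamma_c\ne0$, such that
\[
[\sigma_k(\Theta)]=\gamma_kh^k\quad\mbox{in }H^k(Y,\Omega_Y^k),\qquad1\le k\le c.
\]
We define $\lambda_1,\dots,\lambda_c\in\C$ by
$\sigma_k(\lambda_1,\dots,\lambda_c)=\gamma_k$. They are all nonzero. For
$J\subseteq\{1,\dots,c\}$ let $\lambda_J=\sum_{j\in J}\lambda_j$. The
{\em eigenvalues} of $\cE_q$ are the numbers $\lambda_J$ with $|J|=q$. The only
{\em eigenvalue} of $\cO_Y(-d)$ is $d$. We call the sheaves $\cE_q$ and
$\cO_Y(-d)$, with these eigenvalues, {\em basic sheaves}.

\bigskip
The entries of $\Theta$ are forms of even degree, so they commute. The
Cayley--Hamilton theorem therefore gives
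$\prod_j(\alpha_{\cN^{\vee}}-\lambda_jh)=0$. We need the corresponding relations
for all the exterior powers.

\head{Proposition 3.2.} {\em For $0\le q\le c$ there are a commutative graded
$\C[h]$-algebra $\Gamma_q$, an element $t\in\Gamma_q$ of degree one, and a
homomorphism of graded $\C[h]$-algebras
\[
\rho:\Gamma_q\to\bigoplus_k\Hom^k(\cE_q,\cE_q),
\]
with the following properties.}
\begin{itemize}
\item[a)] {\em $\Gamma_q$ is a free $\C[h]$-module, with a finite homogeneous basis
in degrees $\le q(c-q)$.}
\item[b)] {\em $\rho(t)=\alpha_{\cE_q}$.}
\item[c)] {\em For each $J$ with $|J|=q$ there is a homomorphism
${\rm ev}_J:\Gamma_q\to\C$ with $h\mapsto1$ and $t\mapsto\lambda_J$. Every
$\C$-algebra homomorphism $\Gamma_q\to\C$ with $h\mapsto1$ is one of these.}
\item[d)] {\em If $g\in\Gamma_q$ has degree $k$, then
$\tr\rho(g)=\sum_{|J|=q}{\rm ev}_J(g)\,h^k$ in $H^k(Y,\Omega_Y^k)$.}
\end{itemize}

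\pf Let $P_q\subseteq\C[x_1,\dots,x_c]$ be the ring of polynomials that are
symmetric in the first $q$ variables and in the last $c-q$ variables. Thus
$P_0=\C[\sigma_1,\dots,\sigma_c]$. Map $P_0$ to $\C[h]$ by
$\sigma_k\mapsto\gamma_kh^k$, and put
\[
\Gamma_q=P_q\otimes_{P_0}\C[h],\qquad t=x_1+\dots+x_q .
\]
The graded $P_0$-module $P_q$ is a direct summand of the free module
$\C[x_1,\dots,x_c]$, so it is free. Comparing Hilbert series, the degrees of a basis
are counted by the Gaussian binomial coefficient, which has degree $q(c-q)$. This
proves a).

For $g\in P_q$ and $|J|=q$, let $g_J(x)$ be obtained by substituting the $x_j$ with
$j\in J$ for the first $q$ variables, and the other $x_j$ for the rest. Define
${\rm ev}_J(g)=g_J(\lambda)$ and ${\rm ev}_J(h)=1$. Any homomorphism $P_q\to\C$
extends to the finite extension $\C[x_1,\dots,x_c]$. If it sends each $\sigma_k$ to
$\gamma_k$, the extension is evaluation at a permutation of
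$(\lambda_1,\dots,\lambda_c)$. This proves c).

To define $\rho$, we associate to each $g\in P_q$ a $GL_c$-equivariant polynomial
map
\[
\tilde g:\End(\C^c)\to\End(\Lambda^q\C^c),
\]
whose value at the diagonal matrix with entries $x_1,\dots,x_c$ is the diagonal
matrix with entries $g_J(x)$. There is at most one such map, since diagonalizable
matrices are dense. For $g=\sigma_k$ it is $M\mapsto\sigma_k(M)\cdot{\rm id}$. For
$g=x_1^k+\dots+x_q^k$ it sends $M$ to the action of $M^k$ on $\Lambda^q\C^c$ as a
derivation. These polynomials generate $P_q$, so $\tilde g$ exists for every $g$,
and $g\mapsto\tilde g$ is a graded ring homomorphism. The trace of $\tilde g(M)$ is
the invariant of $M$ corresponding to the symmetric polynomial $\sum_Jg_J$.

All of these are polynomial identities, so they hold for matrices over any
commutative $\C$-algebra. In a local holomorphic frame, $\Theta$ is a matrix of
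$\bar\partial$-closed forms of type $(1,1)$. By equivariance the matrices
$\tilde g(\Theta)$ glue to a $\bar\partial$-closed form on $Y$ with values in
${\mathcal E}nd(\cE_q)$. Its class defines a ring homomorphism on $P_q$, which sends
$\sigma_k$ to $\gamma_kh^k$ and so gives $\rho$. Since $\tilde t(\Theta)$ is the
curvature of $\cE_q$, we get b). The formula for the trace of $\tilde g(M)$ gives d).

\head{Corollary 3.3.} {\em The class $\alpha_{\cE_q}^{\,q(c-q)+1}$ is divisible by
$h$.}

\pf By $(3.2a)$, every homogeneous element of $\Gamma_q$ of degree greater than
$q(c-q)$ is divisible by $h$.

\bigskip
If $h$ were invertible, we could decompose $\cE_q$ into generalized eigenspaces,
with no morphisms between different ones. Of course $h$ is nilpotent. The next
result is the substitute, and its point is that the degrees involved depend only on
$c$.

\head{Proposition 3.4.}
\begin{itemize}
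\item[a)] {\em Let $\cE$ be a basic sheaf, and let $d$ be an integer that is not an
eigenvalue of $\cE$. Then $h^{D+1}v=0$ for all
$v\in\Hom^k(\cE[p],\cO_Y(-d))$ and all $k,p$.}
\item[b)] {\em Let $\mu$ be an eigenvalue of $\cE_q$. There is an element
$u\in\Hom^{2D+1}(\cE_q,\cE_q)$ such that}
\begin{itemize}
\item[(i)] {\em $u^s\ne0$ whenever $s(2D+1)\le m$, and}
\item[(ii)] {\em if $\cE'$ is a basic sheaf not having $\mu$ as an eigenvalue, then
$vu=0$ for all $v\in\Hom^k(\cE_q,\cE'[p])$ and all $k,p$.}
\end{itemize}
\end{itemize}

\pf Every basic sheaf has data $(\Gamma,t,\rho)$ as in $(3.2)$: for $\cO_Y(-d)$ we
take $\Gamma=\C[h]$ and $t=d\cdot h$. Write $\bar\Gamma=\Gamma/(h-1)$. This is a
finite-dimensional algebra, and the values of $t$ at its maximal ideals are the
eigenvalues of the sheaf.

We use the following remark. Suppose $M$ is a graded free $\C[h]$-module with a
homogeneous basis in degrees $\le a$. Then $M_k\to M/(h-1)M$ is bijective for every
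$k\ge a$.

a) Let $\Gamma$ belong to $\cE$. Then $t-d$ is a unit of $\bar\Gamma$. Lift its
inverse to $w\in\Gamma$ of degree $D$. By the remark, $(t-d\cdot h)w=h^{D+1}$. By
$(2.3)$ we have $v\rho(t-d\cdot h)=0$, and hence $h^{D+1}v=0$.

b) Let $\varepsilon\in\bar\Gamma_q$ be the idempotent that is $1$ on the local
factors where $t$ has the value $\mu$, and $0$ on the others. Lift it to
$g\in\Gamma_q$ of degree $2D+1$, and put $u=\rho(g)$. For $s\ge1$, $(3.2d)$ gives
\[
\tr(u^s)=\#\{J:\ |J|=q,\ \lambda_J=\mu\}\cdot h^{s(2D+1)},
\]
which proves (i).

Now let $(\Gamma',t',\rho')$ belong to $\cE'$. The algebra
$\Gamma_q\otimes_{\C[h]}\Gamma'$ is free over $\C[h]$ with a basis in degrees
$\le2D$. It acts on $\bigoplus_k\Hom^k(\cE_q,\cE'[p])$ by
$(a\otimes a')v=\rho'(a')v\rho(a)$, and $t\otimes1-1\otimes t'$ acts as zero by
$(2.3)$. This element is a unit in
$\varepsilon\bar\Gamma_q\otimes_{\C}\bar\Gamma'$, because $\mu$ is not an eigenvalue
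of $\cE'$. So it divides $\varepsilon\otimes1$ in
$\bar\Gamma_q\otimes_{\C}\bar\Gamma'$. By the remark there is a $w$ of degree $2D$
with
\[
g\otimes1=(t\otimes1-1\otimes t')\,w .
\]
Thus $g\otimes1$ acts as zero, which is (ii).

\section{Finite projective dimension}

We keep the hypotheses of \S3, and pass to the affine cones. There the class $h$
becomes zero, so the Atiyah classes of the $\cE_q$ become nilpotent. We will deduce
that the cohomology operators of $R$ act nilpotently on $A$.

\head{Notation 4.1.} Let ${\mathfrak m}$ be the irrelevant ideal of $R$. Let $U$ be
the nonsingular locus of $\Spec R-\{{\mathfrak m}\}$, and let
$V=\Spec A-\{{\mathfrak m}\}$. By $(1.1)$ we have a closed immersion $j:V\to U$ of
nonsingular varieties. Its normal bundle is $\pi^*\cN$, where $\pi:V\to Y$ is the
projection. We put
\[
r=\sum_{q=0}^c\bigl(q(c-q)+1\bigr)=\tfrac16(c+1)(c^2-c+6),\qquad K=(c+1)r .
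\]
Thus $2K=b(c)$.

\head{Proposition 4.2.} {\em The Atiyah class $\alpha$ of $j_*\cO_V$ on $U$
satisfies $\alpha^K=0$.}

\pf Let $\cB=Lj^*j_*\cO_V$. Since $j$ is a regular immersion, the cohomology sheaf
of $\cB$ in degree $-q$ is $\pi^*\cE_q$, for $0\le q\le c$, and there are no others.
The sheaf $\pi^*\cO_Y(-1)$ is trivial, so $h$ pulls back to zero in
$H^1(V,\Omega_V)$. By $(3.3)$ and $(2.2b)$ we get
$\alpha_{\pi^*\cE_q}^{\,q(c-q)+1}=0$. Hence $\alpha_{\cB}^r=0$ by $(2.5a)$.

Now put $\cW=j^*\Omega_U$, and consider the conormal sequence
\[
0\to\pi^*\cN^{\vee}\to\cW\to\Omega_V\to0 .
\]
Let $\beta=Lj^*\alpha\in\Hom^1_{\cW}(\cB,\cB)$. By $(2.2b)$ the image of $\beta^r$ in
$\Hom^r(\cB,\cB)$ is $\alpha_{\cB}^r=0$. So $\beta^r$ factors through
$\cB\otimes\cJ[r]$, where $\cJ$ is the kernel of $\Lambda^r\cW\to\Omega_V^r$. This
kernel lies in the ideal of the exterior algebra generated by a subbundle of rank
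$c$. Therefore the multiplication map $\cJ^{\otimes(c+1)}\to\Lambda^K\cW$ is zero,
and
\[
Lj^*(\alpha^K)=(\beta^r)^{c+1}=0 .
\]
Finally, $\alpha^K$ is a morphism from $j_*\cO_V$ to
$j_*\cO_V\otimes\Omega_U^K[K]=j_*\Lambda^K\cW[K]$. Its adjoint
$\cB\to\Lambda^K\cW[K]$ is $Lj^*(\alpha^K)$ followed by the counit, so it is zero.
Hence $\alpha^K=0$.

\bigskip
We recall the cohomology operators of Gulliksen \cite{Gu} and Eisenbud \cite{E}; see
also \cite[\S9.1]{Av}. Let $(F,\partial)$ be the minimal graded free resolution of
$A$ over $R$. Lift the matrices $\partial$ to matrices $\tilde\partial$ over $S$, and
write
\begin{equation}
\label{eq1}
\tilde\partial^{\,2}=f_1\tilde\tau_1+\dots+f_e\tilde\tau_e .
\end{equation}
The reduction of $\tilde\tau_l$ is a chain map $\tau_l:F\to F[2]$, which defines a
class $\chi_l\in\Ext^2_R(A,A)$. The induced operators on $\Ext^*_R(A,\C)$ commute.
Gulliksen's theorem says that $\Ext_R^*(A,\C)$ is a finitely generated module over
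$\C[\chi_1,\dots,\chi_e]$.

\head{Proposition 4.3.} {\em For each $l$, the class $\chi_l^K$ restricts to zero on
$U$.}

\pf On $U$ there is an exact sequence of locally free sheaves
\begin{equation}
\label{eq2}
0\to\cO_U^{\,e}\to\Omega_S\otimes\cO_U\to\Omega_U\to0,
\end{equation}
whose first map is given by $df_1,\dots,df_e$. Its class has components
$\kappa_l:\Omega_U[1]\to\cO_U[2]$. We first show that
\[
\chi_l|_U=\pm(1\otimes\kappa_l)\circ\alpha .
\]
This is the known factorization of an obstruction class into an Atiyah class and a
Kodaira--Spencer class \cite{KM}, \cite{HT}, and here it can be seen directly.
Differentiating \eqref{eq1} and reducing modulo $f_1,\dots,f_e$ gives
\[
(d\tilde\partial)\,\partial+\partial\,(d\tilde\partial)=\sum_l\tau_l\otimes df_l .
\]
Tensor \eqref{eq2} with $F$. By $(2.2c)$, $d\tilde\partial$ lifts a chain map
representing $\pm\alpha$ to the middle term. The last equation computes the
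boundary of this lift, which is the image of $\pm\alpha$ under the connecting map.
This proves the formula.

It follows that $\pm\chi_l^K|_U$ is the composition
\[
j_*\cO_V\longrightarrow j_*\cO_V\otimes(\Omega_U[1])^{\otimes K}
\longrightarrow j_*\cO_V\otimes(\cO_U[2])^{\otimes K},
\]
where the first map is the $K$-fold iterate of $\alpha$ and the second is
$1\otimes\kappa_l^{\otimes K}$. The symmetric group acts trivially on
$(\cO_U[2])^{\otimes K}$, because the shift is even. As we are in characteristic
zero, $\kappa_l^{\otimes K}$ therefore factors through the projection onto the
symmetric power $\Omega_U^K[K]$. So $\chi_l^K|_U$ factors through $\alpha^K$, which is
zero by $(4.2)$.

\head{Theorem 4.4.} {\em With the hypotheses $(1.1)$, assume $c\ge1$ and
$\depth A>b(c)$. Then $A$ has finite projective dimension over $R$.}

\pf Since $m+1\ge\depth A$, we have $m\ge b(c)\ge3c$, so the results above apply. Let
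$M={\rm RHom}_R(A,A)$, and consider the exact sequence
\[
H^{2K}_{\mathfrak m}(M)\to\Ext^{2K}_R(A,A)\to
H^{2K}(\Spec R-\{{\mathfrak m}\},\widetilde M).
\]
The complex ${\rm R}\Gamma_{\mathfrak m}M={\rm RHom}_R(A,{\rm R}\Gamma_{\mathfrak m}A)$
has no cohomology in degrees less than $\depth A$, so the first term is zero. Away
from the vertex $\widetilde M$ is supported on $V\subseteq U$, so the last term is
$\Ext^{2K}_U(j_*\cO_V,j_*\cO_V)$. By $(4.3)$ we conclude that $\chi_l^K=0$ in
$\Ext^{2K}_R(A,A)$ for every $l$.

By Gulliksen's theorem, $\Ext^*_R(A,\C)$ is then finitely generated over the
finite-dimensional algebra $\C[\chi_1,\dots,\chi_e]/(\chi_1^K,\dots,\chi_e^K)$. So
$\Ext^i_R(A,\C)=0$ for $i\gg0$, and $F$ is finite.

\head{Remark 4.5.} The operators $\chi_l$ are treated one at a time, and the same
exponent $K$ works for all of them. This is why neither the number nor the degrees
of the equations of $X$ enter the bound.

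\section{The main theorem}

In $(5.1)$ and $(5.2)$ we assume $(1.1)$, with $Y$ ACM, $c\ge1$ and $m\ge b(c)$. We
will use the inequalities
\begin{equation}
\label{eq3}
m\ \ge\ (2c+1)(2D+1)\ \ge\ c+2(c-1)(D+1).
\end{equation}
The first holds because $2D+1\le(c^2+2)/2$ and
\[
6\,b(c)-3(2c+1)(c^2+2)=2c^2(c-1)^2+5c^2+10c+6>0 .
\]
In the second the difference is $(2c+4)D-c+3$, which is positive since $D\ge1$ for
$c\ge2$.

Since $\depth A=m+1$, Theorem $(4.4)$ and the Auslander--Buchsbaum formula show that
the minimal graded resolution of $A$ has the form
\[
0\to F_c\to\dots\to F_1\to F_0=R\to A\to0 .
\]
We call $a$ a {\em degree} of $F_i$ if $R(-a)$ is a summand of $F_i$. Let $d>0$ be the
least degree of a nonzero form in $I$. The degrees of $F_1$ are $\ge d$, and by
minimality those of $F_2,\dots,F_c$ are $>d$.

Sheafifying the resolution and restricting it to $Y$, we get a complex
\[
\cF:\qquad\cF_c\to\dots\to\cF_1\to\cF_0=\cO_Y,
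\]
with $\cF_i$ in cohomological degree $-i$. Each $\cF_i$ is a sum of sheaves
$\cO_Y(-a)$, where $a$ runs through the degrees of $F_i$. The cohomology sheaf of
$\cF$ in degree $-q$ is ${\mathcal T}or_q^{\cO_X}(\cO_Y,\cO_Y)=\cE_q$. So $\cF$ is
built from sums of basic sheaves in two ways, and we can compare their eigenvalues.

\head{Proposition 5.1.} {\em The integer $d$ is not an eigenvalue of $\cE_q$ for any
$q\ge2$.}

\pf We first prove the following statement.
\begin{itemize}
\item[(*)] {\em If $\mu$ is an eigenvalue of $\cE_q$ for exactly one $q$, then $\mu$
is a degree of some $F_i$.}
\end{itemize}
The truncation triangles
\[
\tau_{\le-q}\cF\to\cF\to\tau_{>-q}\cF,\qquad
\tau_{<-q}\cF\to\tau_{\le-q}\cF\to\cE_q[q]
\]
show that $\cE_q$ is built from $2c+1$ objects, namely $\cF_0,\dots,\cF_c$ and the
$\cE_{q'}$ with $q'\ne q$. Suppose $\mu$ is not a degree of any $F_i$. Then each of
these objects is a sum of basic sheaves not having the eigenvalue $\mu$. Take $u$ as
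in $(3.4b)$, and apply $(2.5b)$ with $\cT=\cG=\cE_q$ and $v$ the identity. We get
$u^{2c+1}=0$. By \eqref{eq3} this contradicts (i) of $(3.4b)$, and so (*) is proved.

Now order $\C$ lexicographically, first by real part and then by imaginary part.
This makes $\C$ a totally ordered group, and extends the order of ${\mathbb Z}$.
Recall that no $\lambda_j$ is zero.

Suppose the set $J_0=\{j:\lambda_j<0\}$ is not empty. Then $\lambda_{J_0}<\lambda_J$
for every $J\ne J_0$. By (*), $\lambda_{J_0}$ is a degree of some $F_i$. This is
impossible, since $\lambda_{J_0}<0$. Hence all the $\lambda_j$ are positive.

Let $\mu$ be the least of them. Then $0<\mu<\lambda_J$ whenever $|J|\ge2$. So $\mu$ is
an eigenvalue of $\cE_1$ only. By (*) it is a degree of some $F_i$, and since it is
nonzero we have $\mu\ge d$. Therefore $\lambda_J>d$ whenever $|J|\ge2$.

\head{Proposition 5.2.} {\em Let $f\in I$ be a nonzero form of degree $d$. Then the
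section $s$ of $\cN^{\vee}(d)$ defined by $f$ vanishes nowhere on $Y$.}

\pf Put $\cT=\cO_Y(-d)$ and $l=(c-1)(D+1)$. Since $f$ is a minimal generator of $I$,
it determines a direct summand $\cT$ of $\cF_1$. Let $\theta:\cF_1\to\cT$ be a
projection onto it.

The map $\cF_1\to\cF_0$ is zero. Let $\cC$ be the complex
$\cF_c\to\dots\to\cF_1$, with $\cF_1$ now placed in degree zero. Its cohomology sheaf
in degree $1-q$ is $\cE_q$, for $1\le q\le c$. We have natural morphisms
\[
\cF_1\stackrel{\iota}{\longrightarrow}\cC
\stackrel{\nu}{\longrightarrow}\cE_1=\cN^{\vee},
\]
and the restriction of $\nu\iota$ to $\cT$ is $s$.

The cone $\cC'$ of $\iota$ is built from $\cF_2,\dots,\cF_c$, whose summands have
eigenvalues greater than $d$. By $(3.4a)$ and $(2.5c)$, the composition of $\theta$
with $\cC'[-1]\to\cF_1$ is killed by $h^l$. Hence
\[
h^l\theta=\varphi\,\iota\qquad\mbox{for some }\varphi\in\Hom^l(\cC,\cT).
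\]
Next, $\tau_{<0}\cC$ is built from $\cE_2,\dots,\cE_c$. By $(5.1)$ none of these has
the eigenvalue $d$. So, for the same reason, the restriction of $\varphi$ to
$\tau_{<0}\cC$ is killed by $h^l$. Hence
\[
h^l\varphi=\psi\,\nu\qquad\mbox{for some }\psi\in\Hom^{2l}(\cN^{\vee},\cT).
\]
Combining the two equations and restricting to $\cT$, we obtain
\begin{equation}
\label{eq4}
\psi\,s=h^{2l}\qquad\mbox{in }H^{2l}(Y,\Omega_Y^{2l}).
\end{equation}

Suppose $s$ has a zero. Since $\cN$ has rank $c$, a component $Z$ of the zero set has
dimension at least $m-c$, which is at least $2l$ by \eqref{eq3}. Let $\widetilde Z$ be
a projective resolution of singularities of $Z$, with its map $g:\widetilde Z\to Y$.
Then $g^*s=0$, so \eqref{eq4} gives $(g^*h)^{2l}=0$ in
$H^{2l}(\widetilde Z,\Omega_{\widetilde Z}^{2l})$. But the integral of
$(g^*h)^{\dim Z}$ is a nonzero multiple of $\deg Z$. This is a contradiction.

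\bigskip
We can now add equations one at a time, keeping the ambient scheme nonsingular along
$Y$. The same form of induction is used, under a bound on the degree, in
\cite[\S3]{Deg}.

\head{Theorem 5.3.} {\em Let $X\subseteq\PP^N_{\C}$ be a complete intersection, of any
codimension and multidegree. Let $Y\subseteq X$ be a nonsingular {\em ACM} subvariety
of codimension $c$ in $X$, and suppose that $X$ is nonsingular along $Y$. If
\[
\dim Y\ \ge\ \tfrac13(c+1)^2(c^2-c+6),
\]
then $Y$ is a complete intersection in $X$, and hence also in $\PP^N$.}

\pf We use induction on $c$. In all cases $m\ge b(c)\ge\max(1,3c)$, so $R$ is a domain
by $(1.2a)$. If $c=0$, it follows that $I=0$.

Let $c\ge1$, and take a nonzero form $f\in I$ of least degree. Since $R$ is a domain,
$R/(f)$ is the coordinate ring of a complete intersection $X'$ of dimension $n-1$
containing $Y$. Since $\cN^{\vee}$ is a subbundle of $\Omega_X|_Y$, $(5.2)$ says that
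the differential of $f$ on $X$ is nonzero at every point of $Y$. So $X'$ is
nonsingular along $Y$. The codimension of $Y$ in $X'$ is $c-1$, and
$b(c-1)\le b(c)$. By induction $I/(f)$ is generated by $c-1$ forms, so $I$ is
generated by $c$ forms.

\section{Nonsingular complete intersections}

\noindent
{\bf Theorem 6.1.} {\em Let $X\subseteq\PP^N$ be a nonsingular complete intersection of
dimension $n\ge c+b(c)$, and let $Y\subseteq X$ be a nonsingular {\em ACM} subvariety
of codimension $c$. Then}
\begin{itemize}
\item[a)] {\em $Y=X\cap Z$ for a complete intersection $Z\subseteq\PP^N$ of
codimension $c$. In particular $\deg X$ divides $\deg Y$.}
\item[b)] {\em The sequence
$0\to\cN_{Y/X}\to\cN_{Y/\PP^N}\to\cN_{X/\PP^N}|_Y\to0$ splits.}
\end{itemize}
{\em This applies to $c=2$ when $n\ge26$, and to $c=3$ when $n\ge67$.}

\pf By $(5.3)$, $I$ is generated by $c$ forms. Lift them to $S$, and let $Z$ be the
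scheme they define. Together with $f_1,\dots,f_e$ they form a regular sequence
generating the ideal of $Y$ in $S$. Both statements follow. Finally $b(2)=24$ and
$b(3)=64$.

\head{Remark 6.2.} These are the properties considered in the questions of Griffiths
and Harris and of Voisin; see \cite[\S1]{KRR2}. The examples of \cite{KRR2} show that
a) fails in arbitrarily large dimension, already for $c=2$ on a hypersurface, if $Y$
is allowed to be an arbitrary ACM subscheme.

\head{Example 6.3.} a) Let $c\ge1$, let $X$ be the quadric $x_0y_0+\dots+x_cy_c=0$ in
$\PP^{2c+1}$, and let $Y\cong\PP^c$ be given by $x_0=\dots=x_c=0$. Then $Y$ is
nonsingular and ACM, of codimension $c$ in $X$. It has degree one, so it is not a
complete intersection in $X$. Thus the bound in $(5.3)$ must grow with $c$.

b) Let $Y\subseteq\PP^7$ be the Segre variety $\PP^1\times\PP^3$, which is ACM and is
defined by the six minors $p_{ij}$ of a generic $2\times4$ matrix. It has codimension
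two in the nonsingular quadric $X$ with equation $p_{12}+p_{34}=0$. The ideal $I$ is
minimally generated by five quadrics. If $A$ had finite projective dimension over
$R$, the Hilbert--Burch theorem would make them the maximal minors of a $4\times5$
matrix with entries in ${\mathfrak m}$, which is impossible by degree. So $(4.4)$ also
fails without a hypothesis on the depth.

\head{Remark 6.4.} One can also read $(5.3)$ as a statement about a nonsingular ACM
variety $Y\subseteq\PP^N$ of dimension $m$ and of arbitrary codimension. If
$N\ge2m$, general forms of large degree in its ideal define a complete intersection of
dimension $2m$ that is nonsingular along $Y$. If $Y$ is not itself a complete
intersection and $b(c)\le m$, then every complete intersection of dimension at most
$m+c$ containing $Y$ is singular at some point of $Y$.

We do not know whether $b(c)$ can be replaced by a linear function of $c$.

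\end{document}
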